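\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.5in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\CC}{\mathcal C}

\title{Realizing Gromov hyperbolic spaces as convex subsets of real hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a Gromov hyperbolic length space is roughly similar to a convex subset of a real hyperbolic space, possibly of infinite dimension, if and only if it embeds coarsely in a Hilbert space. This replaces the bounded growth hypothesis in the embedding theorem of Bonk and Schramm by a necessary and sufficient condition. Likewise a hyperbolic length space has a rescaling that embeds roughly isometrically in a CAT$(-1)$ space if and only if it embeds coarsely in a CAT$(0)$ space. If the space can be uniformized at an exponent $\e$ then every scaling factor below $\e/2$ can be used, and this bound is optimal. We also prove the corresponding statement at infinity: if an arbitrary metric space embeds quasisymmetrically in a Hilbert space, then its $\alpha$-snowflake embeds there by a biLipschitz map for every $\alpha<1/2$.
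\end{abstract}
\maketitle

\section{Introduction}

In this paper we determine which Gromov hyperbolic spaces are, up to rescaling and a bounded additive error, convex subsets of real hyperbolic space. Bonk and Schramm \cite{BoS00} proved that a geodesic Gromov hyperbolic space with bounded growth at some scale is of this form inside $\mathbb H^n$ for some finite $n$. Their argument applies Assouad's embedding theorem \cite{As83} to the boundary. The growth hypothesis is needed to make the boundary doubling, so the argument does not reach general hyperbolic spaces.

Other parts of the theory survive without any finiteness hypothesis. Butler \cite{Bu20} has shown that the uniformization of Bonk, Heinonen and Koskela \cite{BHK} can be carried out for spaces that are not locally compact, using either distance functions or Busemann functions, and that it applies to hyperbolic fillings of arbitrary metric spaces. His model is the passage from the hyperbolic plane to the upper half plane. In this generality the natural model is the upper half-space over a Hilbert space of any dimension, which we will call a \emph{real hyperbolic space}. We ask when a hyperbolic space actually sits inside the model.

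There is an evident necessary condition, since real hyperbolic spaces embed coarsely in Hilbert spaces. This condition looks very weak. The distortion of a coarse embedding may be arbitrarily bad, and the embedding need not extend to the boundary in any sense. Our main result is that the condition is sufficient.

We give the definitions needed for the statements here and leave the remaining ones to Section \ref{sec:hyperbolic}. Distances are written $|xy|$, and $\la X$ denotes the space $X$ with its metric multiplied by $\la>0$. A map $F$ between metric spaces is a \emph{coarse embedding} if
\[
\rho_-(|xy|)\le |F(x)F(y)|\le\rho_+(|xy|)
\]
for nondecreasing functions $\rho_\pm:[0,\infty)\to[0,\infty)$ with $\rho_-(t)\to\infty$ as $t \to \infty$. It is \emph{roughly isometric} if $|F(x)F(y)|-|xy|$ is bounded. We say that $X$ is \emph{roughly similar} to $X'$ if for some $\la>0$ there is a roughly isometric map $\la X\to X'$ whose image is within bounded distance of every point of $X'$. No space in this paper is assumed to be proper, separable or roughly starlike.

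\begin{thm}\label{main theorem}
Let $X$ be a $\delta$-hyperbolic length space, $\delta>0$. The following are equivalent.
\begin{enumerate}
\item $X$ embeds coarsely in a Hilbert space.
\item There are a number $R$ and a map $\varphi$ from $X$ to a Hilbert space such that $\|\varphi(x)-\varphi(y)\|\le 1$ when $|xy|\le 12\delta+2$ and $\|\varphi(x)-\varphi(y)\|\ge 3$ when $|xy|\ge R$.
\item $X$ is roughly similar to a convex subset of a real hyperbolic space.
\item $X$ embeds roughly isometrically in $L^1(\mu)$ for some measure $\mu$.
\item $X$ embeds quasi-isometrically in $L^1(\mu)$ for some measure $\mu$.
\end{enumerate}
\end{thm}

Thus an estimate at one pair of scales produces an embedding that is accurate at all scales up to an additive constant. The theorem also makes the known description of the obstructions to coarse embeddability, in terms of generalized expanders \cite{Te09}, applicable to (3).

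For general metric spaces nothing of this kind is true. The \emph{Hilbert compression exponent} of a length space is the supremum of all $\gamma \geq 0$ for which there is a map $\Phi$ to a Hilbert space satisfying $C^{-1}|xy|^\gamma-C\le\|\Phi(x)-\Phi(y)\|\le C|xy|+C$ for some $C$ \cite{GK04}. Among coarsely embeddable finitely generated groups this exponent takes every value in $[0,1]$ \cite{ADS09}. Hyperbolic spaces show no such intermediate behavior.

\begin{cor}\label{compression}
A Gromov hyperbolic length space that embeds coarsely in a Hilbert space has Hilbert compression exponent $1$.
\end{cor}

Our method uses only the convexity of the target, so it also settles the analogous question for variable curvature.

\begin{thm}\label{CAT theorem}
A Gromov hyperbolic length space $X$ embeds coarsely in a CAT$(0)$ space if and only if $\la X$ embeds roughly isometrically in a CAT$(-1)$ space for some $\la>0$. In particular every Gromov hyperbolic CAT$(0)$ space has a rescaling that embeds roughly isometrically in a CAT$(-1)$ space.
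\end{thm}

We next describe the scaling factors that can occur. Let $b$ be either the distance function to a point of $X$ or the Busemann function of a geodesic ray in $X$, and set
\[
(x|y)_b=\frac12\big(b(x)+b(y)-|xy|\big).
\]

\begin{defn}\label{def:visual}
A number $\e>0$ is a \emph{visual exponent} for $(X,b)$ if there are a metric $D$ on $X$ and a constant $L\ge1$ such that for all $x\ne y$,
\[
L^{-1}e^{-\e(x|y)_b}\le D(x,y)\le Le^{-\e(x|y)_b}.
\]
\end{defn}

Every $\delta$-hyperbolic space has the visual exponent $(\log 2)/\delta$. Every exponent at which $X$ can be uniformized in the sense of \cite[Theorem 1.4]{Bu20} is visual as well; see Lemma \ref{visual exists}. This includes $\e=1$ for complete CAT$(-1)$ spaces.

\begin{thm}\label{exponent theorem}
Let $X$ be a length space, let $\e$ be a visual exponent for $(X,b)$, and let $0<\la<\e/2$. If $X$ embeds coarsely in a Hilbert space then $\la X$ embeds roughly isometrically in a real hyperbolic space. If $X$ embeds coarsely in a CAT$(0)$ space then $\la X$ embeds roughly isometrically in a CAT$(-1)$ space.
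\end{thm}

The range of $\la$ does not depend on the quality of the coarse embedding. The factor $1/2$ cannot be increased, as the half-space over $\ell^1$ shows (Proposition \ref{sharp}). This example goes back to Foertsch and Schroeder \cite{FS11}, who proved that the exponent $1/2$ is critical for embedding snowflakes of the unit ball of $\ell^1$ in boundaries of CAT$(-1)$ spaces. By Theorem \ref{exponent theorem} their example is the worst possible one among spaces that embed at all.

Our last theorem concerns an arbitrary metric space $(Z,d)$. For $0<\alpha\le1$ the \emph{$\alpha$-snowflake} of $Z$ is the space $(Z,d^\alpha)$. For $0<s,t<1$ we call an injective map $f$ on $Z$ \emph{$(s,t)$-quasisymmetric} if
\begin{equation}\label{weak QS}
d(x,y)\le s\,d(x,z)\quad\Longrightarrow\quad |f(x)f(y)|\le t\,|f(x)f(z)|.
\end{equation}
Every quasisymmetric embedding satisfies \eqref{weak QS} with $t=1/2$ and some $s$. Spaces that admit such a map to a Hilbert space were introduced by Chang, Naor and Ren \cite{CNR} under the name \emph{quasisymmetrically Hilbertian}. They include all spaces having a snowflake that is biLipschitz to a subset of a Hilbert space. We show that there are no others.

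From now on $\CC$ denotes either the class of real Hilbert spaces or the class of complete CAT$(0)$ spaces.

\begin{thm}\label{snowflake theorem}
For a metric space $Z$ the following are equivalent.
\begin{enumerate}
\item For some $0<s,t<1$ there is an $(s,t)$-quasisymmetric map from $Z$ to a member of $\CC$.
\item $Z$ embeds quasisymmetrically in a member of $\CC$.
\item For every $0<\alpha<1/2$ the $\alpha$-snowflake of $Z$ has a biLipschitz embedding in a member of $\CC$.
\item One, or equivalently every, hyperbolic filling of $Z$ embeds coarsely in a member of $\CC$.
\end{enumerate}
When (1) holds, the biLipschitz constant in (3) can be chosen to depend only on $s$, $t$ and $\alpha$.
\end{thm}

Quasisymmetric embeddings between $L^p$ spaces were classified by Naor \cite{Na12}. For Hilbert targets Theorem \ref{snowflake theorem} handles all Banach spaces.

\begin{cor}\label{Banach}
A Banach space embeds quasisymmetrically in a Hilbert space if and only if it embeds coarsely in a Hilbert space.
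\end{cor}

By a theorem of Randrianarivony \cite{Ra06}, these are the Banach spaces that are isomorphic to a subspace of $L^0(\mu)$ for a probability measure $\mu$.

\begin{ex}\label{examples}
The hypotheses of Theorems \ref{main theorem} and \ref{CAT theorem} can fail, and they differ from each other. For $p>2$ the space $\ell^p$ does not embed coarsely in any CAT$(0)$ space \cite{EMN19}. By Theorem \ref{snowflake theorem} the same is then true of its hyperbolic fillings. On the other hand, Kondo \cite{Ko12} constructed a complete CAT$(0)$ space $Z$ in which a sequence of expanders embeds with bounded distortion. No snowflake of $Z$ has a biLipschitz embedding in a Hilbert space. The hyperbolic fillings of $Z$ therefore embed, after rescaling, in a CAT$(-1)$ space but not in a real hyperbolic space.
\end{ex}

\begin{rem}\label{limitations}
Theorem \ref{CAT theorem} is weaker than Theorem \ref{main theorem} in one respect. We do not prove that the image lies within bounded distance of a convex set, so we do not decide whether $X$ is quasi-isometric to a CAT$(-1)$ space. We also leave open the endpoints $\la=\e/2$ and $\alpha=1/2$. Our embeddings depend on $b$ and are not equivariant.
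\end{rem}

All of the proofs pass through \emph{threshold maps}, which distinguish near pairs from far pairs at a prescribed scale and need not be continuous. Hyperbolicity allows a single coarse embedding of $X$ to be reused at every scale of the metric $D$. A minimax construction then makes the resulting maps $1/2$-H\"older, and this is the source of the factor $1/2$.

Several of the individual steps are known. Threshold maps appear in the work of Andoni, Krauthgamer and Razenshteyn on normed spaces \cite{AKR18}. There, following Johnson and Randrianarivony \cite{JR06}, Minty's extension theorem \cite{Mi70} is used to gain H\"older continuity for Hilbert targets. Lemma \ref{smoothing} is a version of this step for CAT$(0)$ targets, modeled on the use of Chebyshev centers in \cite[Chapter 1]{BL00}. The summation over scales is Assouad's. The passage from a snowflake embedding to a convex subset of the half-space follows Bonk and Schramm. The new steps are Propositions \ref{hyperbolic threshold} and \ref{QS threshold}, which extract threshold maps at all scales from a coarse embedding of a hyperbolic space and from a quasisymmetric map.

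The paper is organized as follows. Section \ref{sec:hyperbolic} collects facts about visual exponents and half-spaces. In Section \ref{sec:threshold} we turn threshold maps into snowflake embeddings. Theorems \ref{main theorem}, \ref{CAT theorem} and \ref{exponent theorem} and Corollary \ref{compression} are proved in Section \ref{sec:embed}. Section \ref{sec:filling} treats quasisymmetric maps and hyperbolic fillings, and contains the proofs of Theorem \ref{snowflake theorem} and Corollary \ref{Banach}.

\section{Hyperbolic metric spaces}\label{sec:hyperbolic}

\subsection{Definitions}
We use the notation $u\doteq_c v$ for $|u-v|\le c$ and $u\asymp_C v$ for $C^{-1}v\le u\le Cv$. The subscript is dropped when the constant is independent of the points under consideration.

For $o\in X$ let $(x|y)_o$ be the product $(x|y)_b$ for $b(x)=|xo|$. The space $X$ is \emph{$\delta$-hyperbolic} if
\begin{equation}\label{delta inequality}
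(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta
\end{equation}
for all $x,y,z,o\in X$, and \emph{Gromov hyperbolic} if this holds for some $\delta>0$. The Busemann function of a geodesic ray $\gamma$ is the decreasing limit of $|x\gamma(T)|-T$ as $T\to\infty$. Distance functions and Busemann functions are $1$-Lipschitz, and so
\begin{equation}\label{product bounds}
b(x)-|xy|\le (x|y)_b\le\min\{b(x),b(y)\}.
\end{equation}

The completion of a CAT$(0)$ space is CAT$(0)$, so completeness of the target is no restriction in our theorems. Every $Y\in\CC$ satisfies
\begin{equation}\label{CAT inequality}
|p\sigma(t)|^2\le(1-t)|p\sigma(0)|^2+t|p\sigma(1)|^2-t(1-t)|\sigma(0)\sigma(1)|^2
\end{equation}
for all $p\in Y$ and all constant speed geodesics $\sigma:[0,1]\to Y$. The \emph{$\ell^2$-product} of pointed spaces $(Y_i,o_i)$ is the set of families $(y_i)$ with $\sum|y_io_i|^2<\infty$, with the metric $(\sum|y_iz_i|^2)^{1/2}$. Both choices of $\CC$ contain the Hilbert spaces and are closed under rescaling and $\ell^2$-products.

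\subsection{Visual exponents}
Given $\e$ and $b$ we put $\theta(x,y)=e^{-\e(x|y)_b}$. We allow $x=y$ here, so that $\theta(x,x)=e^{-\e b(x)}\le\theta(x,y)$ by \eqref{product bounds}.

Recall from \cite{Bu20} that $d_{\e,b}$ is the length metric defined by the density $\rho=e^{-\e b}$, and that $\rho$ is a \emph{Gehring--Hayman density} if the geodesics of $X$ minimize $\rho$-length up to a fixed factor. Part (2) of the next lemma serves only to compare our exponents with those of \cite{Bu20}.

\begin{lem}\label{visual exists}
\begin{enumerate}
\item If $X$ is $\delta$-hyperbolic and $b$ is a distance function then $\e=(\log2)/\delta$ is a visual exponent for $(X,b)$ with $L=4$.
\item Suppose that $X$ is geodesic and Gromov hyperbolic, and that every point is within bounded distance of a geodesic issuing from the basepoint of $b$. If $e^{-\e b}$ is a Gehring--Hayman density then $\e$ is a visual exponent for $(X,b)$.
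\end{enumerate}
\end{lem}

\begin{proof}
For (1), inequality \eqref{delta inequality} gives $\theta(x,z)\le2\max\{\theta(x,y),\theta(y,z)\}$. The same holds after $\theta$ is redefined to be $0$ on the diagonal. A function with this property is $4$-biLipschitz to a metric by Frink's lemma \cite[Lemma 2.2.5]{BS07}.

For (2) we have $d_{\e,b}(x,y)\asymp\theta(x,y)\min\{1,|xy|\}$ by \cite[Lemma 4.7]{Bu20}. Define a metric by
\[
D(x,y)=d_{\e,b}(x,y)+\rho(x)+\rho(y),\qquad x\ne y.
\]
By \eqref{product bounds} we always have $\rho(x)\le\theta(x,y)$, and we have $\theta(x,y)\le e^\e\rho(x)$ when $|xy|\le1$. Hence $D\asymp\theta$ off the diagonal.
\end{proof}

If $\e$ is a visual exponent with constant $L$ then any four points, distinct or not, satisfy
\begin{equation}\label{chain}
\theta(x_0,x_3)\le L^2\big(\theta(x_0,x_1)+\theta(x_1,x_2)+\theta(x_2,x_3)\big).
\end{equation}
This follows from the triangle inequality for $D$ when $x_0\ne x_3$, and from $\theta(x_0,x_0)\le\theta(x_0,x_1)$ otherwise.

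The next lemma replaces the projection of a point onto a sphere or horosphere.

\begin{lem}\label{projection}
Let $X$ be a length space, let $x\in X$, and let $k\le b(x)$. Assume that $k\ge0$ if $b$ is a distance function. Then there is $p\in X$ with $k\le b(p)\le k+1$ and $(x|p)_b\ge k$.
\end{lem}

\begin{proof}
We first choose $z\in X$ and $T\ge-k$ such that
\[
b(y)\le|yz|-T\ \text{ for all }y\in X,\qquad |xz|-T\le b(x)+\tfrac12.
\]
For the distance function to $o$ take $z=o$ and $T=0$. For the Busemann function of $\gamma$ take $z=\gamma(T)$ with $T$ large. In both cases $|xz|\ge b(x)+T\ge b(x)-k$.

Join $x$ to $z$ by a curve of length at most $|xz|+\frac12$, and let $p$ be the point reached after length $b(x)-k$. Then $|xp|\le b(x)-k$, which gives $b(p)\ge k$ and hence $(x|p)_b\ge k$. Moreover
\[
b(p)\le|pz|-T\le|xz|+\tfrac12-(b(x)-k)-T\le k+1.\qedhere
\]
\end{proof}

\subsection{Half-spaces}
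For a geodesic space $Y$ let $P(Y)$ be the set $Y\times(0,\infty)$ with the length metric defined by the element $(|dy|^2+ds^2)/s^2$. The distance between $p=(y,s)$ and $q=(z,t)$ is given by
\begin{equation}\label{half space exact}
2\cosh|pq|=\frac{|yz|^2+s^2+t^2}{st}.
\end{equation}
Indeed, a curve in $P(Y)$ can be unrolled into the hyperbolic plane by recording its height and the arclength of its projection to $Y$. This gives the lower bound for $|pq|$, and the bound is attained over a geodesic from $y$ to $z$. It follows from \eqref{half space exact} that
\begin{equation}\label{half space rough}
|pq|\doteq_2 2\log\big(|yz|+\max\{s,t\}\big)-\log s-\log t.
\end{equation}

If $Y$ is a Hilbert space then $P(Y)$ is a real hyperbolic space, and it has the usual Klein and Poincar\'e ball models \cite{DSU17}. If $Y$ is a complete CAT$(0)$ space then $P(Y)$ is the warped product $\R\times_{e^t}Y$, which is CAT$(-1)$ by \cite[Theorem 1.1]{AB04}.

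We need two standard properties of real hyperbolic spaces. Neither depends on the dimension.

\begin{lem}\label{L1}
Every real hyperbolic space embeds isometrically in some $L^1(\mu)$. Every space $L^1(\mu)$ embeds coarsely in a Hilbert space.
\end{lem}

\begin{proof}
The Crofton formula embeds $\mathbb H^n$ isometrically in an $L^1$ space \cite{Ro98}, and each finite subset of a real hyperbolic space lies in a copy of some $\mathbb H^n$. Since ultraproducts of $L^1$ spaces are $L^1$ spaces, the whole space embeds. For the second claim, the $\frac12$-snowflake of $L^1(\mu)$ is isometric to a subset of a Hilbert space \cite[Chapter 8]{BL00}.
\end{proof}

\begin{lem}\label{hull}
Let $S$ be a subset of a real hyperbolic space. Every point of the convex hull of $S$ is within distance $1$ of a geodesic segment with endpoints in $S$.
\end{lem}

\begin{proof}
Let $w$ be a point of the hull, and use the Klein model with $w$ at the origin. Geodesics are straight in this model, so $0=\sum_i c_iv_i$ for finitely many $v_i\in S$ and $c_i>0$. Taking the inner product with $v_1$ shows that $\langle v_1,v_j\rangle\le0$ for some $j$. The Euclidean midpoint of $v_1$ and $v_j$ then has norm at most $1/\sqrt2$. Its hyperbolic distance from $w$ is therefore at most $\operatorname{artanh}(1/\sqrt2)<1$.
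\end{proof}

\section{Threshold maps}\label{sec:threshold}

Throughout this section $(Z,d)$ is an arbitrary metric space.

\begin{defn}\label{def:threshold}
Let $0<a<1$ and $r>0$. A map $\varphi:Z\to Y$ is an \emph{$(a,r)$-threshold map} if
\[
d(x,y)\le ar\ \Longrightarrow\ |\varphi(x)\varphi(y)|\le1,\qquad
d(x,y)\ge r\ \Longrightarrow\ |\varphi(x)\varphi(y)|\ge3.
\]
We say that $Z$ \emph{has threshold maps in $\CC$ with ratio $a$} if for every $r>0$ there is an $(a,r)$-threshold map from $Z$ to a member of $\CC$.
\end{defn}

\subsection{Smoothing and truncation}
We first show that a threshold map is uniformly close to one that is H\"older continuous at small scales.

\begin{lem}\label{smoothing}
Let $Y\in\CC$ and $u>0$. Let $\varphi:Z\to Y$ satisfy $|\varphi(x)\varphi(y)|\le1$ whenever $d(x,y)\le u$. Then there is $\psi:Z\to Y$ such that $|\psi(x)\varphi(x)|\le1$ for all $x$ and
\begin{equation}\label{holder}
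|\psi(x)\psi(y)|^2\le\frac{18\,d(x,y)}{u}\qquad\text{whenever } d(x,y)\le\frac u2.
\end{equation}
\end{lem}

\begin{proof}
Set $\Lambda=18/u$. For $x\in Z$ and $p\in Y$ define
\[
E_x(p)=\sup\big\{|p\varphi(z)|^2-\Lambda d(x,z):\ d(x,z)\le u\big\}.
\]
The points $\varphi(z)$ in this supremum are within distance $1$ of $\varphi(x)$. Thus $E_x$ is finite and continuous, and $E_x(\varphi(x))\le1$. Taking $z=x$ shows that $E_x(p)\ge|p\varphi(x)|^2\ge0$.

By \eqref{CAT inequality}, along every constant speed geodesic $\sigma:[0,1]\to Y$ we have
\begin{equation}\label{strong convex}
E_x(\sigma(t))\le(1-t)E_x(\sigma(0))+tE_x(\sigma(1))-t(1-t)|\sigma(0)\sigma(1)|^2.
\end{equation}
The case $t=\frac12$ shows that minimizing sequences for $E_x$ are Cauchy. Hence $E_x$ has a minimum point, which we call $\psi(x)$. It satisfies $|\psi(x)\varphi(x)|^2\le E_x(\psi(x))\le1$. Applying \eqref{strong convex} to the geodesic from $\psi(x)$ to a point $q$ and letting $t\to0$ gives
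\begin{equation}\label{quadratic growth}
|\psi(x)q|^2\le E_x(q)-E_x(\psi(x)).
\end{equation}

Now let $d(x,y)\le u/2$. We claim that
\begin{equation}\label{compare energy}
E_y(\psi(x))\le E_x(\psi(x))+\Lambda d(x,y).
\end{equation}
Let $z$ satisfy $d(y,z)\le u$, and consider the term $|\psi(x)\varphi(z)|^2-\Lambda d(y,z)$. If $d(x,z)\le u$ then this term is at most the right side of \eqref{compare energy}, by the triangle inequality in $Z$. If $d(x,z)>u$ then $d(y,z)>u/2$, while
\[
|\psi(x)\varphi(z)|\le|\psi(x)\varphi(x)|+|\varphi(x)\varphi(y)|+|\varphi(y)\varphi(z)|\le3.
\]
In that case the term is at most $9-\Lambda u/2=0$. Since $E_x\ge0$, this proves \eqref{compare energy}.

We apply \eqref{quadratic growth} at both $x$ and $y$, and then use \eqref{compare energy} in both orders:
\[
2|\psi(x)\psi(y)|^2\le E_x(\psi(y))-E_y(\psi(y))+E_y(\psi(x))-E_x(\psi(x))\le2\Lambda d(x,y).
\]
This is \eqref{holder}.
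\end{proof}

To add up contributions from different scales we need maps with bounded image.

\begin{lem}\label{truncation}
For each $Y\in\CC$ there are $\hat Y\in\CC$, a point $o\in\hat Y$, and a map $G:Y\to\hat Y$ such that $|G(y)o|=1$ and
\[
\tfrac12\min\{1,|yz|\}\le|G(y)G(z)|\le\min\{2,|yz|\}
\]
for all $y,z\in Y$. In the Hilbert case $o$ can be taken to be the origin.
\end{lem}

\begin{proof}
If $Y$ is a Hilbert space then the kernel $e^{-|yz|^2/2}$ is positive definite \cite{Sc38}. Hence there are unit vectors $G(y)$ in a Hilbert space with
\[
|G(y)G(z)|^2=2\big(1-e^{-|yz|^2/2}\big).
\]
The right side is a concave increasing function of $|yz|^2$ with derivative $1$ at the origin, and it exceeds $\frac14$ when $|yz|=1$. This gives both bounds.

If $Y$ is a complete CAT$(0)$ space then it is also CAT$(1)$. By Berestovskii's theorem \cite[Theorem II.3.14]{BH99} the Euclidean cone $\hat Y$ over $Y$ is a complete CAT$(0)$ space. Let $o$ be its apex and let $G(y)$ be the point at radius $1$ in the direction $y$. Then $|G(y)G(z)|=2\sin(\frac12\min\{\pi,|yz|\})$, and the bounds follow.
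\end{proof}

\begin{lem}\label{spherical}
Suppose that $Z$ has threshold maps in $\CC$ with ratio $a$. Then for each $r>0$ there is a map $\xi_r$ from $Z$ to a sphere of radius $1$ in a member of $\CC$ such that
\begin{equation}\label{spherical upper}
|\xi_r(x)\xi_r(y)|^2\le36\min\Big\{1,\frac{d(x,y)}{ar}\Big\}
\end{equation}
for all $x,y \in Z$, and such that $|\xi_r(x)\xi_r(y)|\ge\frac12$ whenever $d(x,y)\ge r$.
\end{lem}

\begin{proof}
Apply Lemma \ref{smoothing} with $u=ar$ to an $(a,r)$-threshold map, and set $\xi_r=G\circ\psi$ with $G$ as in Lemma \ref{truncation}. For $d(x,y)\le ar/2$ the bound \eqref{spherical upper} follows from \eqref{holder}. For larger distances it follows from $|\xi_r(x)\xi_r(y)|\le2$. If $d(x,y)\ge r$ then $|\psi(x)\psi(y)|\ge3-2=1$, which gives the lower bound.
\end{proof}

\subsection{Snowflake embeddings}

\begin{prop}\label{assouad}
Suppose that $Z$ has threshold maps in $\CC$ with ratio $a$, and let $0<\alpha<\frac12$. Then there are $Y\in\CC$ and $f:Z\to Y$ such that
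\[
|f(x)f(y)|\asymp_{C}d(x,y)^\alpha
\]
for all $x,y\in Z$, with $C=C(a,\alpha)$.
\end{prop}

\begin{proof}
Fix $z_0\in Z$. For $k\in\Z$ let $Y_k$ be the target of $\xi_{2^k}$, rescaled by $2^{k\alpha}$ and pointed at $\xi_{2^k}(z_0)$. Let $Y$ be the $\ell^2$-product of these spaces and put $f(x)=(\xi_{2^k}(x))_{k\in\Z}$. For distinct $x,y$ the bound \eqref{spherical upper} gives
\[
\sum_{k\in\Z}2^{2k\alpha}|\xi_{2^k}(x)\xi_{2^k}(y)|^2
\le36\sum_{a2^k\le d(x,y)}2^{2k\alpha}+\frac{36\,d(x,y)}{a}\sum_{a2^k>d(x,y)}2^{k(2\alpha-1)}.
\]
Both geometric series converge because $0<2\alpha<1$, and the right side is at most $C(\alpha)(d(x,y)/a)^{2\alpha}$. Taking $y=z_0$ shows that $f(x)\in Y$, and the general case gives the upper bound.

For the lower bound choose $k$ with $2^k\le d(x,y)<2^{k+1}$. The $k$th coordinate alone gives $|f(x)f(y)|\ge\frac122^{k\alpha}\ge\frac14d(x,y)^\alpha$.
\end{proof}

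\section{Embedding hyperbolic spaces}\label{sec:embed}

\subsection{From one scale to all scales}
Let $X$ be a length space and let $\e$ be a visual exponent for $(X,b)$, with metric $D$ and constant $L$. Looking at $(X,D)$ at the scale $e^{-\e k}$ amounts to looking at $X$ at unit scale along the level $b=k$. A single map on $X$ can therefore serve at every scale of $D$. We set
\[
R_0=2+\frac2\e\log(3L^2).
\]

\begin{prop}\label{hyperbolic threshold}
Suppose that there are $Y\in\CC$, a map $\varphi_0:X\to Y$ and a number $R$ such that
\begin{equation}\label{one scale}
|xy|\le R_0\ \Longrightarrow\ |\varphi_0(x)\varphi_0(y)|\le1,\qquad
|xy|\ge R\ \Longrightarrow\ |\varphi_0(x)\varphi_0(y)|\ge3.
\end{equation}
Then $(X,D)$ has threshold maps in $\CC$ with ratio $a=L^{-4}(2+e^{\e R/2})^{-1}$.
\end{prop}

\begin{proof}
Let $r>0$ and define $k\in\R$ by $e^{-\e k}=Lar$. If $D(x,y)\ge r$ then
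\begin{equation}\label{far pair}
\theta(x,y)\ge\frac rL=\frac{e^{-\e k}}{L^2a}\ge e^{-\e k}.
\end{equation}
If there is no such pair then a constant map is an $(a,r)$-threshold map, so we may assume that there is one. When $b$ is a distance function we have $\theta\le1$, and \eqref{far pair} then shows that $k\ge0$. Thus in all cases Lemma \ref{projection} assigns to each $x$ with $b(x)\ge k$ a point $p_x$ satisfying
\[
k\le b(p_x)\le k+1,\qquad\theta(x,p_x)\le e^{-\e k}.
\]

Let $\{e_x\}_{x\in X}$ be the standard basis of $\ell^2(X)$ and fix $y_0\in Y$. Define $\varphi:X\to Y\times\ell^2(X)$ by
\[
\varphi(x)=\begin{cases}(\varphi_0(p_x),0)&\text{if }b(x)\ge k,\\ (y_0,3e_x)&\text{if }b(x)<k.\end{cases}
\]

Suppose first that $0<D(x,y)\le ar$. Then $\theta(x,y)\le e^{-\e k}$, so \eqref{product bounds} gives $b(x)\ge k$ and $b(y)\ge k$. By \eqref{chain} we have $\theta(p_x,p_y)\le3L^2e^{-\e k}$. Consequently
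\[
|p_xp_y|=b(p_x)+b(p_y)-2(p_x|p_y)_b\le2+\frac2\e\log(3L^2)=R_0,
\]
and therefore $|\varphi(x)\varphi(y)|\le1$.

Suppose next that $D(x,y)\ge r$. If $b(x)<k$ or $b(y)<k$ then the second coordinate gives $|\varphi(x)\varphi(y)|\ge3$. Otherwise $(p_x|p_y)_b\ge k-\frac12|p_xp_y|$. Combining this with \eqref{far pair} and \eqref{chain} yields
\[
\frac{e^{-\e k}}{L^2a}\le\theta(x,y)\le L^2e^{-\e k}\big(2+e^{\e|p_xp_y|/2}\big).
\]
By the choice of $a$ this means that $|p_xp_y|\ge R$. Hence $|\varphi(x)\varphi(y)|\ge3$ in this case too.
\end{proof}

\begin{prop}\label{rough embedding}
Assume the hypothesis of Proposition \ref{hyperbolic threshold} and let $0<\la<\e/2$. Then there are $Y'\in\CC$ and a roughly isometric map $F:\la X\to P(Y')$. The additive error depends only on $\e$, $L$, $R$ and $\la$.
\end{prop}

\begin{proof}
Apply Propositions \ref{hyperbolic threshold} and \ref{assouad} to $(X,D)$ with $\alpha=\la/\e$. We obtain $f:X\to Y'$ such that $|f(x)f(y)|\asymp e^{-\la(x|y)_b}$ for $x\ne y$. Define
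\[
F(x)=\big(f(x),e^{-\la b(x)}\big).
\]
By \eqref{product bounds} the heights of $F(x)$ and $F(y)$ are both at most $e^{-\la(x|y)_b}$. For $x\ne y$ formula \eqref{half space rough} therefore gives
\[
|F(x)F(y)|\doteq-2\la(x|y)_b+\la b(x)+\la b(y)=\la|xy|.\qedhere
\]
\end{proof}

\subsection{Proofs of the embedding theorems}

\begin{proof}[Proof of Theorem \ref{exponent theorem}]
A coarse embedding of $X$ in a member of $\CC$ satisfies \eqref{one scale} for some $R$, once the target has been rescaled. We can thus apply Proposition \ref{rough embedding}. The space $P(Y')$ is a real hyperbolic space in the Hilbert case and a CAT$(-1)$ space in the CAT$(0)$ case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CAT theorem}]
One direction follows from Theorem \ref{exponent theorem} and Lemma \ref{visual exists}(1). The other holds because CAT$(-1)$ spaces are CAT$(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main theorem}]
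Rescaling a coarse embedding shows that (1) implies (2). Lemma \ref{L1} shows that (3) implies (4), since a rescaling of $L^1(\mu)$ is isometric to $L^1(\mu)$. Clearly (4) implies (5), and (5) implies (1) by Lemma \ref{L1} again.

Now assume (2). Let $b$ be a distance function, and take $\e=(\log2)/\delta$ and $L=4$ as in Lemma \ref{visual exists}(1). Then
\[
R_0=2+2\delta\log_248\le2+12\delta,
\]
so \eqref{one scale} holds. Proposition \ref{rough embedding} gives $\la>0$ and a roughly isometric map $F$ from $\la X$ to a real hyperbolic space.

Given $x,y\in X$, join them by a curve of length at most $|xy|+1$, parametrized by arclength. Its image under $F$ is a quasigeodesic whose constants do not depend on $x$ and $y$. By the stability of quasigeodesics \cite[Theorem III.H.1.7]{BH99}, the geodesic from $F(x)$ to $F(y)$ lies within a uniformly bounded distance of $F(X)$. By Lemma \ref{hull} the convex hull of $F(X)$ then lies within bounded distance of $F(X)$. Thus $X$ is roughly similar to this hull, which proves (3).
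\end{proof}

For Corollary \ref{compression} we weight the maps of Lemma \ref{spherical} in the way that Guentner and Kaminker \cite{GK04} weight the edges of a tree.

\begin{proof}[Proof of Corollary \ref{compression}]
Let $X$ be $\delta$-hyperbolic, let $b$ be a distance function, and take $\e=(\log2)/\delta$ and $L=4$. By Proposition \ref{hyperbolic threshold} we can apply Lemma \ref{spherical} to $(X,D)$. For each integer $k\ge0$ let $\eta_k$ be the resulting map $\xi_r$ with $r=e^{-\e k}$. Its values are unit vectors in a Hilbert space. Fix $0<\beta<\frac12$, put $w(t)=\max\{t,0\}^\beta$, and define
\[
\Phi(x)=\big(w(b(x)-k)\,\eta_k(x)\big)_{k\ge0}.
\]
Only finitely many coordinates of $\Phi(x)$ are nonzero.

Suppose that $|xy|\le1$. Then $(x|y)_b\ge b(x)-1$, so \eqref{spherical upper} gives $\|\eta_k(x)-\eta_k(y)\|^2\le Ce^{-\e(b(x)-k)}$. It follows that
\begin{align*}
\|\Phi(x)-\Phi(y)\|^2&\le2C\sum_kw(b(x)-k)^2e^{-\e(b(x)-k)}\\
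&\qquad+2\sum_k\big(w(b(x)-k)-w(b(y)-k)\big)^2.
\end{align*}
Both sums are bounded independently of $x$ and $y$, the second because $\sum_{j\geq 1}j^{2\beta-2}<\infty$. Since $X$ is a length space, we conclude that $\|\Phi(x)-\Phi(y)\|\le C'|xy|+C'$ for all $x,y$.

For the lower bound let $x\neq y$ with $b(x)\ge b(y)$, so that $b(x)-(x|y)_b\ge\frac12|xy|$. If $k\ge(x|y)_b+2\delta$ then $D(x,y)\ge e^{-\e k}$, and hence $\|\eta_k(x)-\eta_k(y)\|\ge\frac12$. For unit vectors $v,v'$ and $t\ge0$ we have
\[
\|v-v'\|\le\|v-tv'\|+|t-1|\le2\|v-tv'\|.
\]
The $k$th coordinate of $\Phi(x)-\Phi(y)$ therefore has norm at least $\frac14w(b(x)-k)$. Summing over these $k$ gives $\|\Phi(x)-\Phi(y)\|^2\ge c|xy|^{2\beta+1}$ for some $c>0$ once $|xy|$ is large. The compression exponent is thus at least $\beta+\frac12$, and we let $\beta\to\frac12$.
\end{proof}

\subsection{Sharpness}
We use Enflo's inequality \cite{En69}. It states that for any map from $\{0,1\}^n$ to a Hilbert space, the sum of the squared lengths of the $2^{n-1}$ long diagonals is at most the sum of the squared lengths of the $n2^{n-1}$ edges.

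\begin{prop}\label{sharp}
Let $X=P(\ell^1)$ and $b(y,s)=-\log s$. Then $X$ embeds coarsely in a Hilbert space and $1$ is a visual exponent for $(X,b)$. If $\la X$ embeds roughly isometrically in a real hyperbolic space then $\la\le\frac12$.
\end{prop}

\begin{proof}
By \eqref{half space exact}, $b$ is the Busemann function of the ray $t\mapsto(0,e^t)$. For distinct points $p=(y,s)$ and $q=(z,t)$, formula \eqref{half space rough} shows that $e^{-(p|q)_b}$ is comparable to
\[
D(p,q)=\|y-z\|_1+\max\{s,t\},
\]
and this defines a metric. Let $f$ be an isometric embedding of the $\frac12$-snowflake of $\ell^1$ in a Hilbert space $H$. By \eqref{half space rough} the map $(y,s)\mapsto(f(y),\sqrt s)$ is roughly isometric from $\frac12X$ to $P(H)$. Lemma \ref{L1} now shows that $X$ embeds coarsely in a Hilbert space.

Let $F$ be a roughly isometric map from $\la X$ to a real hyperbolic space. The constants below are independent of $n$. For $v\in\{0,1\}^n\subset\ell^1$, the distance in $X$ from $(v,1)$ to $(0,n)$ is $\log n$ up to a bounded error. In the Poincar\'e ball centered at $F(0,n)$, the points $u_v=F(v,1)$ therefore satisfy $1-\|u_v\|^2\asymp n^{-\la}$. The distance formula in the ball gives
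\[
\|u_v-u_{v'}\|^2\asymp n^{-2\la}\big(\cosh|u_vu_{v'}|-1\big).
\]
If $v$ and $v'$ are adjacent then $|u_vu_{v'}|$ is bounded, so $\|u_v-u_{v'}\|^2\le Cn^{-2\la}$. If they are opposite then $|u_vu_{v'}|\doteq2\la\log n$, so $\|u_v-u_{v'}\|^2\ge C^{-1}$ for large $n$. Enflo's inequality gives $1\le C^2n^{1-2\la}$ for all large $n$, and hence $\la\le\frac12$.
\end{proof}

\section{Quasisymmetric maps and hyperbolic fillings}\label{sec:filling}

\subsection{Threshold maps from quasisymmetric maps}
A quasisymmetric map separates near points from far points, but it does so at a scale in the target that varies with the location. We will select this scale so that it changes slowly, and then record the map over a window of nearby scales. Since $Z$ is not assumed to be connected or uniformly perfect, the selection is made separately on each chain component.

\begin{prop}\label{QS threshold}
Let $f:Z\to Y$ be $(s,t)$-quasisymmetric, with $Y\in\CC$. Then $Z$ has threshold maps in $\CC$ with a ratio $a$ depending only on $s$ and $t$.
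\end{prop}

\begin{proof}
Choose an integer $m\ge1$ with $3\cdot2^{109}t^m\le1$ and put $a=(s/2)^{m+2}$. Fix $r>0$ and let $u=ar$. A \emph{chain} is a finite sequence in $Z$ whose consecutive terms are at distance at most $u$. Being joined by a chain is an equivalence relation. For equivalent points $x,y$ let $n(x,y)$ be the least number of steps in a chain joining them. We call an equivalence class \emph{large} if it contains two points at distance at least $r$.

Let $K$ be a large class. For $x\in K$ define
\begin{align*}
A(x)&=\sup\{|f(x)f(y)|:\ d(x,y)\le u\},\\
B(x)&=\sup\{|f(x)f(y)|:\ d(x,y)\le2u/s\}.
\end{align*}
We have $A(x)>0$, because $f$ is injective and $K$ has more than one point.

We first show that $B(x)$ is finite and that
\begin{equation}\label{gap}
B(x)\le t^m|f(x)f(z)|\qquad\text{whenever }d(x,z)\ge r.
\end{equation}
Put $u_j=(2/s)^{j+1}u$, so that $u_0=2u/s$ and $u_{m+1}=r$. Some point of $K$ is at distance at least $r/2\ge u_m$ from $x$. Along a chain from $x$ to that point, the distance from $x$ increases by at most $u$ in each step. For $1\le j\le m$ we can therefore find $z_j\in K$ with
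\[
u_j\le d(x,z_j)\le2u_j=su_{j+1}.
\]
If $d(x,y)\le u_0$ then repeated use of \eqref{weak QS} gives
\[
|f(x)f(y)|\le t|f(x)f(z_1)|\le\dots\le t^m|f(x)f(z_m)|.
\]
Thus $B(x)$ is finite. If $d(x,z)\ge r$ then $d(x,z_m)\le s\,d(x,z)$, and one more use of \eqref{weak QS} proves \eqref{gap}.

We next claim that if $y$ is joined to $x$ by a chain with $n$ steps then
\begin{equation}\label{chain growth}
|f(x)f(y)|\le2^nB(x).
\end{equation}
This is clear for $n=0$. For $n\ge1$ let $y'$ be the predecessor of $y$ in the chain. If $d(x,y')\le u/s$ then $d(x,y)\le2u/s$, and \eqref{chain growth} holds by the definition of $B$. Otherwise $d(y',y)\le s\,d(y',x)$, so $|f(y')f(y)|\le|f(y')f(x)|$ by \eqref{weak QS}. Then $|f(x)f(y)|\le2|f(x)f(y')|$, and \eqref{chain growth} follows by induction.

By \eqref{chain growth} and the triangle inequality, $A(y)\le3\cdot2^{n(x,y)}B(x)$ for all $y\in K$. The function
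\[
\sigma(x)=\sup_{y\in K}2^{-n(x,y)}A(y)
\]
therefore satisfies
\begin{equation}\label{sigma}
A(x)\le\sigma(x)\le3B(x).
\end{equation}
It also satisfies $\sigma(y)\le2\sigma(x)$ whenever $d(x,y)\le u$. Set
\[
\ell(x)=\lceil\log_2\sigma(x)\rceil,\qquad I(x)=\{\ell(x)+1,\dots,\ell(x)+108\}.
\]
Then $|\ell(x)-\ell(y)|\le1$ whenever $d(x,y)\le u$. For $j\in I(x)$, inequalities \eqref{sigma} and \eqref{gap} and the choice of $m$ give
\begin{equation}\label{window}
2^j\le2^{109}\sigma(x)\le|f(x)f(z)|\qquad\text{whenever }d(x,z)\ge r.
\end{equation}

We put $\tilde f=f$ on the large classes. On each remaining class we let $\tilde f$ be any constant map to $Y$, and we put $I(x)=\{1,\dots,108\}$. For $j\in\Z$ let $G_j:2^{-j}Y\to\hat Y_j$ and $o_j\in\hat Y_j$ be given by Lemma \ref{truncation}. Form the $\ell^2$-product of the spaces $(\hat Y_j,o_j)$, with one factor for each pair $(K,j)$ consisting of a class $K$ and an integer $j$. Define a map $\varphi$ from $Z$ to this product by
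\[
\varphi(x)_{(K,j)}=\begin{cases}G_j(\tilde f(x))&\text{if }x\in K\text{ and }j\in I(x),\\ o_j&\text{otherwise.}\end{cases}
\]

Suppose that $d(x,y)\le u$. Then $x$ and $y$ lie in the same class, and $\varphi(x)=\varphi(y)$ unless this class is large. If it is large then at most two integers belong to exactly one of $I(x)$ and $I(y)$. Each of these contributes $1$ to $|\varphi(x)\varphi(y)|^2$. An integer $j$ belonging to both contributes at most $4^{-j}A(x)^2\le4^{\ell(x)-j}$. Hence
\[
|\varphi(x)\varphi(y)|^2\le2+\sum_{i\ge1}4^{-i}<3.
\]

Suppose instead that $d(x,y)\ge r$. Let $K$ be the class of $x$ and let $j\in I(x)$. If $\varphi(y)_{(K,j)}=o_j$ then this coordinate contributes $1$. Otherwise $y\in K$, so $K$ is large, and the coordinate contributes at least $\frac14$ by \eqref{window} and Lemma \ref{truncation}. Hence $|\varphi(x)\varphi(y)|^2\ge108/4=27$.

After the target is rescaled by $1/\sqrt3$, the map $\varphi$ is an $(a,r)$-threshold map.
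\end{proof}

\subsection{Hyperbolic fillings}
We use the fillings of \cite[Section 5]{Bu20}, which are modeled on those of \cite[Chapter 6]{BS07}. Fix $\kappa>1$ and $\tau>\max\{3,\kappa/(\kappa-1)\}$. For each $n\in\Z$ choose a maximal $\kappa^{-n}$-separated set $S_n\subset Z$. The filling $X$ is a graph whose vertices are the pairs $(z,n)$ with $z\in S_n$. Distinct vertices $(z,n)$ and $(z',n')$ are joined by an edge of length $1$ when $|n-n'|\le1$ and the balls $B(z,\tau\kappa^{-n})$ and $B(z',\tau\kappa^{-n'})$ meet. This graph is connected and Gromov hyperbolic. By \cite[Lemma 5.6]{Bu20}, any two vertices $v=(z,n)$ and $v'=(z',n')$ satisfy
\begin{equation}\label{filling distance}
|vv'|\doteq_c2\log_\kappa\big(d(z,z')+\kappa^{-\min\{n,n'\}}\big)+n+n',
\end{equation}
with $c=c(\kappa,\tau)$.

\begin{proof}[Proof of Theorem \ref{snowflake theorem}]
A biLipschitz embedding of a snowflake is quasisymmetric, so (3) implies (2). We have already noted that (2) implies (1). Propositions \ref{QS threshold} and \ref{assouad} show that (1) implies (3), with the stated dependence of the constant.

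Assume (3), and let $X$ be any hyperbolic filling of $Z$. Take $Y\in\CC$ and $f:Z\to Y$ with $|f(x)f(y)|\asymp d(x,y)^\alpha$ for some $0<\alpha<\frac12$. Send the vertex $v=(z,n)$ to
\[
F(v)=(f(z),\kappa^{-\alpha n})\in P(Y).
\]
Comparing \eqref{half space rough} with \eqref{filling distance} gives $|F(v)F(v')|\doteq\alpha(\log\kappa)|vv'|$. We extend $F$ to a coarse embedding of $X$ by moving each point to a nearest vertex. In the CAT$(0)$ case the completion of $P(Y)$ belongs to $\CC$. In the Hilbert case $P(Y)$ embeds coarsely in a Hilbert space by Lemma \ref{L1}. Thus (4) holds for every filling.

Conversely, suppose that some filling $X$ has a coarse embedding $\varphi_0$ in a member of $\CC$. Let $0<a<\frac12$ and $r>0$, and choose $n$ with $\kappa^{-n}\le ar<\kappa^{-n+1}$. For $x\in Z$ choose $z_x\in S_n$ with $d(x,z_x)<\kappa^{-n}$, and put $v_x=(z_x,n)$. By \eqref{filling distance},
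\begin{align*}
d(x,y)\le ar\ &\Longrightarrow\ |v_xv_y|\le2\log_\kappa(\kappa+3)+c,\\
d(x,y)\ge r\ &\Longrightarrow\ |v_xv_y|\ge2\log_\kappa(a^{-1}-1)-c.
\end{align*}
The first bound is independent of $a$ and $r$. We rescale the target of $\varphi_0$ so that points within this distance have images at distance at most $1$. The second bound is independent of $r$ and tends to infinity as $a\to0$. For a sufficiently small $a$ the map $x\mapsto\varphi_0(v_x)$ is therefore an $(a,r)$-threshold map for every $r$. Proposition \ref{assouad} now gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Banach}]
If a Banach space $E$ embeds quasisymmetrically in a Hilbert space, then by Theorem \ref{snowflake theorem} one of its snowflakes has a biLipschitz embedding there. Such a map is a coarse embedding of $E$.

Conversely, a coarse embedding of $E$ in a Hilbert space becomes an $(a,r)$-threshold map for some $a$ and $r$ once the target is rescaled. Composing it with the dilations of $E$ gives threshold maps with the same ratio at every scale. By Proposition \ref{assouad} the space $E$ then embeds quasisymmetrically in a Hilbert space.
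\end{proof}

\end{document}
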